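\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\D}{D}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
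\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fF{\mathfrak{F}}

\title[Lagrangian coverings in every dimension]{Lagrangian coverings and surface decompositions for locally complete families of hyperk\"ahler manifolds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
O'Grady conjectured that every projective hyperk\"ahler manifold is covered by Lagrangian subvarieties. Voisin proposed a stronger property, the existence of a surface decomposition. We prove both, for every $n\geq 3$, for all manifolds of K3$^{[n]}$-type with a polarization of square $2$ and divisibility $1$. More generally, we prove them for at least $\lfloor\sqrt n\rfloor$ locally complete families of dimension $2n$.

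The very general member of these families is not a moduli space of sheaves on a K3 surface. We show that the Lagrangian correspondences defined by exact triangles on a K3 surface of genus $2$ nevertheless deform to it.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$, with symplectic form $\sigma$. When $X$ is a moduli space of sheaves on a K3 surface $S$, each Fano threefold containing $S$ as an anticanonical divisor is a potential source of Lagrangian subvarieties of $X$, by an observation of Tyurin. Beauville \cite{Beauville} asked whether these subvarieties move and fill up $X$. Mattei \cite{Mattei} proved that they do for a six-dimensional moduli space on a K3 surface of genus $9$, and explained the result through a twisted K3 surface derived equivalent to $S$.

If $X$ is deformed to a manifold of Picard rank one, the K3 surfaces and the Lagrangian fibrations disappear. A conjecture of O'Grady predicts that $X$ is still covered by Lagrangian subvarieties; see \cite{VoisinLef} for its relation to the Lefschetz standard conjecture. Voisin \cite{VoisinTri} suggested that more is true. She calls $X$ \emph{surface decomposable} if there are smooth projective surfaces $\Sigma_1,\dots,\Sigma_n$ with holomorphic $2$-forms $\sigma_i$, a smooth projective variety $\Gamma$, and generically finite surjective morphisms
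\begin{equation}\label{EqDecomposition}
X\xleftarrow{\ \phi\ }\Gamma\xrightarrow{\ \psi\ }\Sigma_1\times\dots\times\Sigma_n,\qquad \phi^*\sigma=\psi^*(\sigma_1+\dots+\sigma_n).
\end{equation}
Products of curves in the $\Sigma_i$ then give a Lagrangian covering of $X$.

In Picard rank one, the cases in the literature rest on explicit projective models. They include varieties of lines on cubic fourfolds \cite{VoisinStab}, double EPW sextics \cite{IlievManivel}, the examples of \cite{VoisinTri}, and some moduli spaces of small dimension attached to Gushel--Mukai fourfolds \cite{FGLZ,FGLZcube}. Feyzbakhsh, Guo, Liu and Zhang \cite{FGLZ} construct moving Lagrangians in an infinite series of locally complete families. Their Lagrangians depend on $8$ parameters, so they cannot cover in large dimension. Our first result holds in every dimension.

\begin{theorem}[= Theorem~\ref{ThmSquareTwo}]\label{ThmIntroTwo}
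Let $n\geq 3$. Every hyperk\"ahler manifold of K3$^{[n]}$-type with a polarization of square $2$ and divisibility $1$ is surface decomposable.
\end{theorem}

These manifolds are the higher-dimensional analogues of double EPW sextics studied in \cite{OGradyInv,FMOS}. They are the first term of a longer list. Let $(S,H)$ be a K3 surface of genus $2$, and write $H^2(S^{[n]},\Z)=H^2(S,\Z)\oplus\Z\delta$, where $2\delta$ is the class of the Hilbert--Chow divisor. For $0\leq j<\sqrt{n-1}$, set
$$h_{n,j}\coloneqq\frac{(n-1)H-j\delta}{\gamma},\qquad \gamma\coloneqq\gcd(n-1,j).$$
This class has square $2(n-1)(n-1-j^2)/\gamma^2$ and divisibility $(n-1)/\gamma$. It is ample on the very general deformation of the pair $(S^{[n]},h_{n,j})$. Hence it determines a $20$-dimensional irreducible component $\fF_{n,j}$ of the moduli space of polarized manifolds of K3$^{[n]}$-type.

\begin{theorem}[= Theorem~\ref{ThmAll} and Corollary~\ref{CorCover}]\label{ThmIntroAll}
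Assume $n\geq j^2+\max(j,3)$. Then every $(X,h)\in\fF_{n,j}$ is surface decomposable. In particular, $X$ is covered by Lagrangian subvarieties, and by algebraically coisotropic subvarieties of each codimension $k\leq n$.
\end{theorem}

For each $n\geq3$, this gives at least $\lfloor\sqrt n\rfloor$ distinct components. Theorem~\ref{ThmIntroTwo} is the case $j=0$.

The proof has two parts. In \S\ref{SecDeform} we show that simple complexes on $S$, and suitable exact triangles between them, deform algebraically over a whole $20$-dimensional period space. We transport them to a Hilbert scheme by Addington's functor \cite{Addington}. They are unobstructed there because they deform along infinitely many hypersurfaces of the period space, each coming from a family of twisted K3 surfaces. Using the Hilbert scheme to reach noncommutative deformations of $S$ is an idea of Markman and Mehrotra \cite{MarkmanMehrotra}. The same functor is applied to moduli spaces of sheaves in \cite{ReedeZhang}. The correspondences we deform are of the kind studied by Nakajima \cite{Nakajima} and Markman \cite{MarkmanBN}.

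In \S\ref{SecDecomp} we join a general point of $X$ to the fixed locus of an antisymplectic involution by a chain of triangles. The third vertices of these triangles lie on an auxiliary hyperk\"ahler fourfold. A positivity argument lets us place $n$ of these vertices on a uniruled divisor and the others on a Lagrangian surface. The base of the uniruled divisor then provides the surfaces in \eqref{EqDecomposition}. This step is modelled on Voisin's criterion in \cite{VoisinTri}, which combines a triangle variety with a coisotropic subvariety fibred over a surface.

We do not prove O'Grady's conjecture in general. Both the involution and the fourfold come from a Mukai vector of square $2$. For fixed $n\geq3$, the method therefore reaches only finitely many components of the moduli space.

\subsection*{Notations and conventions}
We work over $\C$. Functors are derived, $E^\vee$ is the derived dual, and $\hom$ and $\ext^i$ denote dimensions. A complex $E$ is \emph{simple} if $\Hom(E,E)=\C$ and $\Ext^{<0}(E,E)=0$. The Beauville--Bogomolov form is denoted $q$. We omit pullbacks of forms when the maps are clear. Germs are taken in the analytic topology.

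\section{Preliminaries}

\subsection{The K3 surface of genus $2$}

We fix an integer $d\geq2$. In the main theorem it will be $d=n-1-j^2$.

\begin{lemma}\label{LemmaK3}
There is a K3 surface $S$ with $\Pic(S)=\Z H\oplus\Z H'$, where $H$ is ample, $H^2=2$, $H\cdot H'=0$ and $H'^2=-2c<0$, such that $(d+1)H-\delta$ is ample on $S^{[d+2]}$.
\end{lemma}

\begin{proof}
For a K3 surface of genus $2$ and Picard rank one, the nef cone of $S^{[m]}$ is spanned by $H$ and $\frac{m+1}{2}H-\delta$ \cite[Prop.~10.3]{BayerMacri}. Since $d+1>\frac{d+3}{2}$, the class $(d+1)H-\delta$ is ample over a dense Zariski open subset of the moduli space of K3 surfaces of genus $2$. As $c\geq2$ varies, the surfaces with the required Picard lattice are dense in infinitely many distinct divisors. Some of them lie in this open subset.
\end{proof}

We fix such an $S$. Every curve on it has even degree, so all curves in $|H|$ are integral, and $|H|$ defines a double cover $S\to\PP^2$. We denote $\iota$ the covering involution and $C_0\subset S$ its fixed curve.

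\subsection{Cohomology and moduli spaces of sheaves}\label{SecModuli}

In the Mukai lattice $\Lambda$ of $S$, consider
$$e\coloneqq(1,0,-d),\qquad r\coloneqq(0,H,0),\qquad N\coloneqq\Z e\oplus\Z r .$$
Then $e^2=2d$, $r^2=2$ and $\langle e,r\rangle=0$. For $v\in N$ put $n(v)\coloneqq v^2/2+1$. For $a\in\Z$ put
$$v_a\coloneqq e+ar,\qquad n_a\coloneqq n(v_a)=d+1+a^2 .$$
The moduli space $M(v_a)\simeq S^{[n_a]}$ parametrizes the sheaves $\cI_Z(aH)$. The moduli space $M(r)$ is a hyperk\"ahler fourfold of K3$^{[2]}$-type. It parametrizes torsion-free sheaves of rank $1$ and degree $1$ on the curves of $|H|$.

For $v=r$ or $v=v_a$, a quasi-universal family defines Mukai's Hodge isometry $\theta_v\colon v^\perp\to H^2(M(v),\Z)$ \cite{YoshiokaAb}. The vector $dr-je$ is orthogonal to $v_j$, and Grothendieck--Riemann--Roch gives
\begin{equation}\label{EqPolarization}
\theta_{v_j}(dr-je)=\pm\big((n_j-1)H-j\delta\big).
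\end{equation}
We denote
$$\cD\coloneqq\{[x]\in\PP(N^\perp\otimes\C)\mid x^2=0,\ \langle x,\bar x\rangle>0\}.$$
Through $\theta_v$, the germ of $\cD$ at the period of $S$ is the deformation space of $M(v)$ together with the class generating $\theta_v(N\cap v^\perp)$. It is the same germ for all these $v$.

Let $\cA\subset\D^b(S)$ be the category of complexes $E$ with cohomology in degrees $0$ and $1$, such that $\cH^1(E)$ has finite support and $\cH^0(E)$ has no nonzero subsheaf of finite support. It is a tilt of the category of coherent sheaves, so there are no negative Ext groups between its objects.

\begin{definition}
An object of $\D^b(S)$ is \emph{admissible} if it is simple, lies in $\cA$, and has Mukai vector in $N$.
\end{definition}

At an admissible object $E$, the moduli space of simple complexes is smooth of dimension $2n(E)$, where $n(E)\coloneqq n(v(E))$. It carries Mukai's symplectic form \cite{Mukai,Inaba}.

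\subsection{Technical lemmas}

\begin{definition}
Let $Y$ be an irreducible variety, or algebraic space, of dimension $2n$, with a generically nondegenerate rational $2$-form $\sigma$. We call $Y$ \emph{decomposable} if \eqref{EqDecomposition} holds with dominant generically finite rational maps $\phi,\psi$ and rational $2$-forms $\sigma_i$.
\end{definition}

This notion is birational. The condition on $\psi$ follows from the others, since $\phi^*\sigma^n\neq0$. For a projective hyperk\"ahler manifold we recover Voisin's definition. Indeed, we may resolve $\phi$ and $\psi$. If $\sigma_1$ had a pole along a curve $C$, then $\phi^*\sigma$ would have a pole along any divisor dominating $C\times\Sigma_2\times\dots\times\Sigma_n$.

\begin{lemma}\label{LemmaTwoOfThree}
Let $(Y_i,\omega_i)$, $i=1,2,3$, be as in the definition, with $\dim Y_i=2m_i$. Let $Z\subset Y_1\times Y_2\times Y_3$ be irreducible of dimension $m_1+m_2+m_3$. Assume that $Z$ dominates each factor and that $\pm\omega_1\pm\omega_2\pm\omega_3$ vanishes on $Z$ for some choice of signs. If two of the $Y_i$ are decomposable, so is the third.
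\end{lemma}

\begin{proof}
Say $Y_1$ and $Y_2$ are decomposable, and put $k=m_1+m_2$. Pull back their decompositions to $Z$. After changing signs, we get a generically finite cover $Z'$ of $Z$, with maps to $k$ surfaces $\Sigma_i$, on which $\omega_3=\sum_{i=1}^k\sigma_i$.

A general point $z\in Z'$ lies over general points of $Y_1$ and $Y_2$. So, near $z$, the variety $Z'$ is a Lagrangian submanifold of $Y_3\times\prod\Sigma_i$ which is smooth over $Y_3$. Let $V_i$ be the tangent plane of $\Sigma_i$ at the image of $z$. The kernel $I\subset\bigoplus V_i$ of $T_zZ'\to TY_3$ is isotropic of dimension $k-m_3$.

Choose a basis of each $V_i$. Any Lagrangian subspace of $\bigoplus V_i$ is transverse to one of the $2^k$ coordinate Lagrangians. Applying this to a Lagrangian containing $I$, we find lines $\ell_i\subset V_i$ such that $I\to\bigoplus V_i/\ell_i$ is injective. Choose a set $J$ of $k-m_3$ indices such that $I\to\bigoplus_{i\in J}V_i/\ell_i$ is bijective. For $i\in J$, choose a curve $C_i\subset\Sigma_i$, smooth at the image of $z$ with tangent line $\ell_i$. The locus in $Z'$ which maps to $C_i$ for all $i\in J$ is \'etale over $Y_3$ at $z$. On it we have $\omega_3=\sum_{i\notin J}\sigma_i$, a sum of $m_3$ terms.
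\end{proof}

\begin{lemma}\label{LemmaSpecialization}
Let $\cX\to T$ be a smooth projective family of hyperk\"ahler manifolds over an irreducible variety. If $X_t$ is decomposable for $t$ very general in a nonempty analytic open subset of $T$, then all fibres are decomposable.
\end{lemma}

\begin{proof}
The data \eqref{EqDecomposition} form countably many algebraic families, so one of them dominates $T$. We may therefore assume that $T$ is a smooth curve with a local parameter $t$ at a point $0$, that the generic fibre has a decomposition, and that the fibre to be treated is $X_0$. Let $\sigma$ be a relative symplectic form near $X_0$. After a finite base change, the surfaces $\Sigma_i$ have semistable models. Write $\sigma_i=t^{a_i}\sigma_i'$, where $\sigma_i'$ is a section of the relative dualizing sheaf which is nonzero on some component $\Sigma_{i,0}$ of the special fibre.

We use the weight function of Musta\c{t}\u{a} and Nicaise \cite{MustataNicaise}. For a divisorial valuation $\nu$ on the total space with $\nu(t)>0$, set
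$$w(\nu)\coloneqq\frac{1+\operatorname{ord}_\nu(\sigma^n\wedge dt/t)}{\nu(t)}.$$
By the ramification formula, $w$ is unchanged under generically finite maps. On $\cX$ we have $w\geq0$, with equality only for the smooth divisor $X_0$. The fibre product of the semistable models, with its special fibre as boundary, is toroidal, hence log canonical. On it we have $w\geq\sum a_i$, with equality for the divisor $\prod\Sigma_{i,0}$.

Valuations on either side extend to $\Gamma$, so the two minima agree. Hence some divisor $\Gamma_0$ on a model of $\Gamma$ dominates both $\prod\Sigma_{i,0}$ and $X_0$. After a further base change, both maps are \'etale at its generic point. As $\sigma=\sum t^{a_i}\sigma_i'$ is regular there, all $a_i$ are nonnegative. Restricting this identity to $\Gamma_0$ gives a decomposition of $X_0$.
\end{proof}

The last lemma says that a Lagrangian surface in a very general fourfold intersects other subvarieties as if it could be moved freely.

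\begin{lemma}\label{LemmaPositivity}
Let $F$ be a projective fourfold of K3$^{[2]}$-type and Picard rank one, whose transcendental lattice has only scalar Hodge endomorphisms. Let $D\subset F$ be a prime divisor and $R\subset F$ a Lagrangian surface. Let $V\subset F^{k+l}$ be an irreducible closed subvariety of dimension $k+2l$. Assume that, at some smooth point, $TV$ is transverse to a subspace $\ell_1\oplus\dots\oplus\ell_{k+l}$, where $\ell_i\subset TF$ is a hyperplane for $i\leq k$ and a Lagrangian plane for $i>k$. Then $V$ meets $D^k\times R^l$.
\end{lemma}

\begin{proof}
Let $h$ be the real ample class with $q(h)=1$. We have $H^4(F,\Q)=\Sym^2H^2(F,\Q)$ and $\int x^4=3q(x)^2$. The class $q^\vee\in H^4(F,\Q)$ dual to $q$ satisfies $\int q^\vee xy=25\,q(x,y)$ \cite{OGradyNum}. By assumption, the Hodge classes of degree $4$ lie in the span of $h^2$ and $q^\vee$. Since $\int_R\sigma\bar\sigma=0$ and $\int_Rh^2>0$, the class $[R]$ is a positive multiple of $25h^2-q^\vee$.

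Let $\omega_I,\omega_J,\omega_K$ be the K\"ahler forms of the hyperk\"ahler metric with $[\omega_I]=h$. Let $\alpha_1,\dots,\alpha_{20}$ be an orthogonal basis of $h^\perp\cap H^{1,1}(F,\mathbb R)$ with $q(\alpha_i)=-1$. Then $q^\vee=[\omega_I^2+\omega_J^2+\omega_K^2]-\sum\alpha_i^2$, so
\begin{equation}\label{EqLagClass}
25h^2-q^\vee=[\Pi]+\frac12\sum_{i=1}^{20}\big((h+\alpha_i)^2+(h-\alpha_i)^2\big),\qquad \Pi\coloneqq4\omega_I^2-\omega_J^2-\omega_K^2 .
\end{equation}
As the Picard rank is one, the K\"ahler cone is the positive cone \cite{Boucksom}. Hence the classes $h\pm\alpha_i$ are nef.

For a complex subspace $\ell$ of a tangent space, put $\epsilon_\ell\coloneqq\bigwedge_s i\,\xi_s\wedge\bar\xi_s$, where $(\xi_s)$ is a unitary basis of the annihilator of $\ell$. The form $\omega_I$ is a positive multiple of the average of $\epsilon_\ell$ over all hyperplanes. We claim that $\Pi$ is a positive multiple of the average of $\epsilon_\ell$ over all Lagrangian planes.

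This average is an $\mathrm{Sp}(2)$-invariant $(2,2)$-form. Since $\bigwedge^2\C^4$ is the sum of two non-isomorphic irreducible representations, it equals $x\omega_I^2+y(\omega_J^2+\omega_K^2)$ for some $x,y$. Its product with $\omega_J^2+\omega_K^2=\sigma\bar\sigma$ vanishes, which gives $2x+8y=0$. Its product with $\omega_I^2$ is positive, which gives $3x+2y>0$. The claim follows.

Now expand $[V]\cdot[D^k\times R^l]$ using \eqref{EqLagClass} and $[D]\in\mathbb R_{>0}h$. Each term is the integral over $V$ of a product of nef classes and closed strongly positive forms, so it is nonnegative. One term is the integral of $\omega_I^{\boxtimes k}\boxtimes\Pi^{\boxtimes l}$. By the claim and the transversality assumption, this form is strictly positive at some point of $V$. So the intersection number is positive.
\end{proof}

\section{Deforming complexes and exact triangles}\label{SecDeform}

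The goal of this section is to let admissible objects move over the whole of $\cD$, although $S$ does not.

\begin{theorem}\label{ThmDeform}
There exist a smooth pointed variety $(B,b_0)$, whose germ is identified with the germ of $\cD$ at the period of $S$, and an algebraic space $\cP\to B$ locally of finite type, with a relative $2$-form $\omega$ on its smooth locus, such that the following holds.
\begin{enumerate}
\item Each admissible object $E$ defines a point of $\cP_{b_0}$, at which $\cP\to B$ is smooth. The germ of $(\cP_{b_0},\omega)$ at this point is the germ at $E$ of the moduli space of simple complexes on $S$, with Mukai's form.
\item For $v=r$ or $v=v_a$, the subset $M(v)\subset\cP_{b_0}$ has an analytic open neighbourhood $\cM(v)$ in $\cP$ which is smooth and proper over a neighbourhood of $b_0$. The period of the fibre $M(v)_b$ is $\theta_v(b)$.
\end{enumerate}
\end{theorem}

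The theorem will be proved in \S\ref{SecTwisted}.

\subsection{Relative moduli spaces}

For a smooth projective family, simple complexes on the fibres are parametrized by an algebraic space locally of finite type over the base \cite{Lieblich}. The same holds for twisted complexes, by passing to a Severi--Brauer scheme.

\begin{lemma}\label{LemmaProper}
Let $\mathcal Q\to T$ be such a moduli space over a smooth base. Let $M$ be a compact open subset of a fibre $\mathcal Q_0$, along which $\mathcal Q\to T$ is smooth. Assume that $\Hom(E,E')=0$ for distinct points $E,E'\in M$. Then $M$ has an analytic open neighbourhood which is Hausdorff, smooth and proper over a neighbourhood of $0$.
\end{lemma}

\begin{proof}
Near a point $(E,E)$, a nonzero map between the two complexes is an isomorphism, so the diagonal is closed there. By semicontinuity, distinct points of $M$ have disjoint neighbourhoods. Hence the boundary of the diagonal misses a neighbourhood of the compact set $M\times M$, and $M$ has a Hausdorff neighbourhood. A submersion of manifolds is proper near a compact fibre.
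\end{proof}

Let $M\coloneqq M(v_1)\simeq S^{[d+2]}$, with universal sheaf $\cI$ on $S\times M$, and let
$$\Phi\colon\D^b(S)\to\D^b(M),\qquad \Phi(E)\coloneqq p_{M*}(\cI^\vee\otimes p_S^*E).$$
Up to duals, a twist and a shift, this is the functor defined by the universal ideal sheaf. Addington \cite{Addington} proved that the composite of the latter with its right adjoint is $\mathrm{id}\oplus[-2]\oplus\dots\oplus[-2d-2]$. Consequently, whenever $\Ext^{<0}(E,E')=0$,
\begin{equation}\label{EqAddington}
\Phi\colon\Ext^i(E,E')\xrightarrow{\ \sim\ }\Ext^i(\Phi E,\Phi E')\qquad\text{for } i\leq1 .
\end{equation}

By \eqref{EqPolarization} and Lemma~\ref{LemmaK3}, the group $\theta_{v_1}(N\cap v_1^\perp)$ is generated by an ample class. Let $\cM\to B$ be a smooth projective family with fibre $M$ at $b_0$, locally universal for this polarization. The period map identifies the germ of $B$ with that of $\cD$. We freely replace $B$ by an \'etale neighbourhood of $b_0$.

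The complexes $\Phi E$ will deform only as twisted complexes. Fix a sheaf $E_1\in M(e)$. The complex $\Phi E_1$ has rank $-2d$. On the moduli stack $M\times B\mathbb G_m$, the line bundle $\det\Phi E_1$ therefore has weight $\pm2d$, and its trivializations form a $\mu_{2d}$-gerbe over $M$. By proper base change, this gerbe extends to a $\mu_{2d}$-gerbe $\cG\to\cM$.

By Gabber's theorem \cite{deJong}, the Brauer class of $\cG$ is represented by a Severi--Brauer scheme $\cY\to\cM$. Pullback, followed by tensor product with the twisted tautological line bundle, embeds twisted complexes fully faithfully in $\D^b(\cY)$. From now on $\Phi$ denotes the resulting functor $\D^b(S)\to\D^b(\cY_{b_0})$. It still satisfies \eqref{EqAddington}.

We define $\cP\to B$ as the moduli space of simple complexes on the fibres of $\cY\to B$. By \eqref{EqAddington}, $\Phi$ is injective on admissible objects and bijective on tangent spaces. Since its source is smooth, it identifies the germ of the moduli space at $E$ with the germ of $\cP_{b_0}$ at $\Phi E$.

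To define $\omega$, trivialize the line bundle with fibres $H^2(\cY_b,\cO)$. Let $\mathcal K$ be a perfect complex on $U\times_B\cY$, with $U$ smooth over $B$. The class $\ch_2(\mathcal K)$ in relative Hodge cohomology has a K\"unneth component in $H^0(U,\Omega^2_{U/B})\otimes H^2(\cY_b,\cO)$. This gives a $2$-form $\omega_{\mathcal K}$. It is compatible with pullback and does not change if $\mathcal K$ is tensored with a line bundle from $U$. So it descends to a form $\omega$ on the smooth locus of $\cP\to B$. Moreover,
\begin{equation}\label{EqAdditive}
\omega_{\mathcal K}=\omega_{\mathcal K'}+\omega_{\mathcal K''}\quad\text{for every exact triangle }\mathcal K'\to\mathcal K\to\mathcal K''.
\end{equation}

For a family $\cE$ on $U\times S$, the same construction gives Mukai's form \cite[Ch.~10]{HuybrechtsLehn}. By Grothendieck--Riemann--Roch, $\omega_{\Phi\cE}$ is obtained by pairing it with the component of $\ch_2(\cI)$ in $H^0(S,\Omega^2)\otimes H^2(M,\cO)$. This component is nonzero because $\theta_{v_1}$ is injective. After rescaling, $\omega$ therefore restricts to Mukai's form.

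\subsection{Twisted K3 surfaces}\label{SecTwisted}

Let $(V,0)$ be the $19$-dimensional base of a locally universal family of deformations $(S_t,H)$ of $(S,H)$. For each $k\geq1$ we construct a different embedding of the germ of $V$ in $B$.

Let $\Theta_k$ be the autoequivalence of $\D^b(S)$ given by tensor product with $\cO(-kH')$, followed by the inverse of the spherical twist in $\cO_S$. The twist acts on $\Lambda$ by $(x,y,z)\mapsto(-z,y,-x)$. With $\rho\coloneqq d+ck^2$ and $u_k\coloneqq(1,kH',-ck^2)$, we get
$$\Theta_k(e)=(\rho,-kH',-1),\qquad\Theta_k(r)=r,\qquad\Theta_k(u_k)=(0,0,-1).$$
Consider the gerbe of $\rho$-th roots of $\cO_S(kH')$. Let $\cT$ be the tautological root and $\beta\coloneqq c_1(\cT)=kH'/\rho$. This $\mu_\rho$-gerbe extends to a gerbe $\cS_k$ on the family $(S_t)$, over an \'etale neighbourhood of $0$.

If $E$ is admissible with $v(E)=xe+yr$, the twisted complex $\Theta_k(E)\otimes\cT$ has determinant $\cO(yH)$, which extends over $V$. For a simple complex the trace $\Ext^2\to H^2(\cO)$ is bijective, and it sends the obstruction class of the complex to that of its determinant. Hence the relative moduli space of simple twisted complexes on $\cS_k/V$ is smooth over $V$ at $\Theta_k(E)\otimes\cT$, of relative dimension $2n(E)$. This is Mukai's theorem in families; see \cite[Thm.~1.4]{Perry}.

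In particular, for $v=r$ or $v=v_a$, Lemma~\ref{LemmaProper} gives a deformation $\cM_k(v)$ of $M(v)$ over the germ of $V$.

\begin{lemma}\label{LemmaPeriods}
The period of $\cM_k(v)$ at $t$ is $\theta_v(p_k(t))$, where $p_k(t)\coloneqq[\Theta_k^{-1}(\exp(-\beta)\sigma_{S_t})]$. The map $p_k$ identifies the germ of $V$ with the germ of $\cD_k\coloneqq\cD\cap u_k^\perp$. These smooth hypersurface germs are pairwise distinct.
\end{lemma}

\begin{proof}
We argue as for twisted sheaves in \cite{YoshiokaTw}. The rational Chern character of the twisted universal complex on $S_t\times\cM_k(v)_t$ is a Hodge class, and it is locally constant in $t$. At $t=0$ it is obtained from that of the universal family of $M(v)$ by applying $\Theta_k$ and multiplying by $\exp(\beta)$. A twist coming from the moduli space does not affect $\theta_v$. Applying this correspondence to $\sigma_{S_t}$ gives the first assertion.

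The isometry $\exp(\beta)\Theta_k$ maps the rational span of $e,r,u_k$ onto $H^0\oplus\Q H\oplus H^4$. The second assertion then follows from the local Torelli theorem for $(S,H)$.

Finally, the vectors $(1,0,d)$ and $(0,H',0)$ lie in $N^\perp$. Their products with $u_k$ are $ck^2-d$ and $-2ck$. The ratio of these numbers is strictly monotone in $k$, so the hyperplanes $u_k^\perp\cap N^\perp$ are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmDeform}]
Let $\widehat\cO$ be the complete local ring of $B$ at $b_0$, and let $f_k\in\widehat\cO$ be an equation of $\cD_k$. By Lemma~\ref{LemmaPeriods}, the family $\cM_k(v_1)$ is the restriction of $\cM$ to $\cD_k$. We work over the Artinian quotients of $\widehat\cO/f_k$.

The universal complex of $\cM_k(v_1)$ defines a relative integral functor $\Phi_k$, by the same formula as $\Phi$. It takes values in complexes on the moduli stack. Choose a deformation $\widetilde E_1$ of $\Theta_k(E_1)\otimes\cT$. The trivializations of $\det\Phi_k(\widetilde E_1)$ form a $\mu_{2d}$-gerbe, which agrees with $\cG$ on the closed fibre. By topological invariance of the \'etale site, it agrees with $\cG$ on every infinitesimal thickening. So we may regard $\Phi_k$ as taking values in complexes on $\cY$. On the closed fibre it sends $\Theta_k(E)\otimes\cT$ to $\Phi E$.

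Let $E$ be admissible and $m=2n(E)$. By \eqref{EqAddington}, the complete local ring of $\cP$ at $\Phi E$ has the form $\widehat\cO[[x_1,\dots,x_m]]/I$. Applying $\Phi_k$ to the universal deformation of $\Theta_k(E)\otimes\cT$ gives a local homomorphism
$$(\widehat\cO/f_k)[[x_1,\dots,x_m]]\longrightarrow(\widehat\cO/f_k)[[y_1,\dots,y_m]]$$
which kills $I$. It is bijective on relative cotangent spaces, again by \eqref{EqAddington}, so it is an isomorphism. Thus every element of $I$ is divisible by $f_k$. The $f_k$ are infinitely many pairwise non-associate primes in a factorial ring, so $I=0$. This proves (1).

The neighbourhood $\cM(v)$ now exists by Lemma~\ref{LemmaProper}. The functor $\Phi_k$ identifies it with $\cM_k(v)$ over $\widehat\cO/f_k$. By Lemma~\ref{LemmaPeriods}, its period map agrees with $\theta_v$ modulo every $f_k$, hence everywhere. This proves (2).
\end{proof}

\subsection{Exact triangles}

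\begin{proposition}\label{PropTriangle}
Let $E'\to E\xrightarrow{\varphi}G\to E'[1]$ be an exact triangle of admissible objects such that
$$\hom(E,G)=\ext^1(G,E')=1,\qquad\hom(G,E)=0 .$$
Then there is a germ $\cZ$ of algebraic subvariety of $\cP\times_B\cP\times_B\cP$ at $(E',E,G)$ with the following properties.
\begin{enumerate}
\item It is smooth over $B$ of relative dimension $n(E')+n(E)+n(G)$, and $\cZ_{b_0}$ parametrizes the deformations of the triangle on $S$.
\item On its fibres, $\omega_E=\omega_{E'}+\omega_G$.
\item Its projections to the factors of $E'$ and $E$ are smooth. If $\hom(E',E)=1$, so is the projection to the factor of $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
\'Etale locally at $(E,G)\in\cP\times_B\cP$, represent the relative $R\Hom$ between the two universal complexes by a minimal complex of free modules. By \eqref{EqAddington} it begins with $\cO\xrightarrow{s}\cO^{\oplus m}$ in degrees $0$ and $1$, where $m=\ext^1(E,G)$. Let $\cZ$ be the zero locus of $s$. Over $\cZ$ the map $\Phi(\varphi)$ extends. Its shifted cone is a family of simple complexes deforming $\Phi E'$. This embeds $\cZ$ in the triple product.

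Along the fibre over $b_0$, the differential of $s$ is, up to sign,
$$\Ext^1(E,E)\oplus\Ext^1(G,G)\to\Ext^1(E,G),\qquad(\xi,\eta)\mapsto\varphi\xi-\eta\varphi .$$
By Serre duality $\Ext^2(E,G)=0$, so we have an exact sequence
$$\Ext^1(G,G)\to\Ext^1(E,G)\to\Ext^1(E',G)\to\Ext^2(G,G)\to0 .$$
Its last two nonzero terms have dimension $1$, so the first map is onto. Hence $\cZ$ is smooth over the factor of $E$. Since $m=\langle v(E),v(G)\rangle+1$, the relative dimension of $\cZ$ over $B$ is
$$2n(E)+2n(G)-m=n(E')+n(E)+n(G).$$
This proves (1), and (2) is \eqref{EqAdditive}.

The tangent space of $\cZ_{b_0}$ is therefore Lagrangian. It contains no nonzero vector whose components along $E$ and $G$ vanish. Taking orthogonals, it surjects onto the tangent space at $E'$.

Finally, assume $\hom(E',E)=1$. In the exact sequence
$$\Ext^1(E,E)\to\Ext^1(E,G)\to\Ext^2(E,E')\to\Ext^2(E,E)\to0$$
the last two nonzero terms have dimension $1$. The first map is then onto, so $\cZ$ is smooth over the factor of $G$.
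\end{proof}

\subsection{The fixed locus}

The manifolds $M(e)_b$ carry a class of square $2$. Their antisymplectic involutions are studied in \cite{OGradyInv,FMOS}. We need to follow the fixed locus as $b$ tends to $b_0$.

\begin{lemma}\label{LemmaFixed}
Let $P_0\subset C_0$ consist of $n_0$ distinct points. There is a germ $\mathcal L\subset\cM(e)$ at $\cI_{P_0}$, smooth over $B$, with Lagrangian fibres, such that $\mathcal L_{b_0}$ parametrizes the nearby subsets of $C_0$. Each $\mathcal L_b$ is open in an algebraic subvariety of $M(e)_b$.
\end{lemma}

\begin{proof}
Put $X=S^{[n_0]}$ and $\overline X=S^{(n_0)}$. By \cite{Namikawa}, the contraction $X\to\overline X$ extends to the Kuranishi families, over a finite map $\Def(X)\to\Def(\overline X)$. By \cite{MarkmanGalois}, this map is the quotient by the reflection in $\delta$.

The involution $\iota$ acts compatibly on both families. It fixes $H$ and $\delta$, and acts by $-1$ on their orthogonal complement. On periods orthogonal to $H$, it therefore acts projectively as the reflection in $\delta$. So $\iota$ fixes the image of $B$ in $\Def(\overline X)$ pointwise, and it acts fibrewise on the family $(\overline X_b)$.

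Near $P_0$ the contraction is an isomorphism. There the action is antisymplectic, by continuity. Its fixed locus $\mathcal L$ is smooth over $B$, with Lagrangian fibres. The preimage in $M(e)_b$ of the whole fixed locus in $\overline X_b$ is a compact analytic subset. It is algebraic because $M(e)_b$ has a line bundle of positive square, hence is projective.
\end{proof}

\section{Surface decompositions}\label{SecDecomp}

\subsection{Elementary triangles}

Let $P,A\subset S$ be disjoint finite sets with $|P|+|A|=n_a$. Put
$$K_a(P,A)\coloneqq\cI_P\otimes\cI_A^\vee\otimes\cO(aH).$$
This complex has $\cH^0=\cI_P(aH)$ and $\cH^1=\cO_A$. Its complex of local endomorphisms has no negative cohomology and has $\cH^0=\cO_S$. So it is admissible, with Mukai vector $v_a$.

Let $C\in|jH|$, $j\geq1$, be a smooth curve. It has genus $g=j^2+1$. Let $P,A$ be disjoint finite sets away from $C$, and let $P',A'$ be disjoint finite subsets of $C$. Assume that the cardinalities make the two complexes below defined.

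\begin{lemma}\label{LemmaElementary}
There is an exact triangle $E'\to E\to G\to E'[1]$ of admissible objects with
\begin{equation}\label{EqElementary}
E'=K_a(P,A\sqcup A'),\quad E=K_{a+j}(P\sqcup P',A),\quad G=\cO_C\big((a+j)H+A'-P'\big).
\end{equation}
It satisfies $v(G)=jr$, $\hom(G,E)=0$, and
\begin{gather*}
\hom(E,G)=h^0(\cO_C(A')),\qquad\ext^1(G,E')=h^0(\cO_C(P')),\\
\hom(E',E)=1+h^0(K_C-A'-P').
\end{gather*}
\end{lemma}

\begin{proof}
The equation of $C$ is a section of $\cI_{A'}\otimes\cI_{P'}(C)$, hence gives a map $\cI_{A'}^\vee\to\cI_{P'}(C)$. Its cone is $\cO_C(C+A'-P')$. This is clear away from $A'$. Near $A'$ it follows by dualizing $0\to\cO(-C)\to\cI_{A'}\to\cO_C(-A')\to0$. Tensoring with $\cI_P\otimes\cI_A^\vee(aH)$, which is a line bundle near $C$, gives the triangle.

We have $\Hom(G,E)=0$ because $\cH^0(E)$ is torsion-free. A map from $\cI_{P'}$ to a line bundle on $C$ factors through $\cO_C(-P')$, which gives $\hom(E,G)$. Next, $G^\vee=\cO_C(-aH-A'+P')[-1]$, so
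$$\Ext^1(G,E')=\Hom\big(\cI_{A'},\cO_C(P'-A')\big)=H^0(\cO_C(P')).$$
Finally, $\Hom(E',E)=H^0(\cI_{A'\sqcup P'}(C))$. The last formula follows from $H^1(\cO_S)=0$ and $\cO_C(C)=K_C$.
\end{proof}

Proposition~\ref{PropTriangle} thus applies whenever $h^0(\cO_C(A'))=h^0(\cO_C(P'))=1$. All three projections are smooth if $A'$ and $P'$ are general and
\begin{equation}\label{EqAcute}
|A'|\leq g,\qquad|P'|\leq g,\qquad|A'|+|P'|\geq g .
\end{equation}

For $0\leq s\leq n_a$, the objects $K_a(P,A)$ with $|A|=s$ form a connected open subset of $\cP_{b_0}$ of dimension $2n_a$. Likewise, the line bundles of Mukai vector $jr$ on smooth curves of $|jH|$ form a connected open subset of dimension $2j^2+2$. We will use only finitely many points of these sets. Join them by paths, and cover the paths by finitely many charts of the smooth morphism $\cP\to B$. For $b$ near $b_0$, the germs at the chosen points of one such set then meet $\cP_b$ inside a single irreducible component. We denote these components
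$$W(a,s)\quad\text{and}\quad J(j),$$
respectively, and equip them with $\omega$.

From now on, $b$ is very general and close to $b_0$. The manifolds $M(v)_b$ are projective of Picard rank one. By GAGA, they are open algebraic subspaces of $\cP_b$. Hence $W(a,0)$ is birational to $M(v_a)_b$, and $J(1)$ is birational to the fourfold $F\coloneqq M(r)_b$.

\subsection{Polarizations of square $2$}

By \cite{CMP}, every projective fourfold of K3$^{[2]}$-type contains a uniruled divisor. Fix such a prime divisor $D\subset F$. Choose a resolution $\widetilde D\to D$ on which the maximal rationally connected fibration is a morphism $\widetilde D\to\Sigma$ to a smooth projective variety. The form $\omega$ has generic rank $2$ on $\widetilde D$ and descends to $\Sigma$. So $\Sigma$ is a surface, and
\begin{equation}\label{EqUniruled}
\omega|_{\widetilde D}=\sigma_\Sigma
\end{equation}
for a holomorphic $2$-form $\sigma_\Sigma$ on $\Sigma$. The preimage of a general very ample curve of $\Sigma$ maps onto a Lagrangian surface $R\subset F$. The triple $(F,D,R)$ satisfies the assumptions of Lemma~\ref{LemmaPositivity}.

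\begin{proposition}\label{PropBase}
The spaces $W(0,s)$, for $0\leq s\leq n_0$, and the space $W(1,0)$ are decomposable, with all surfaces equal to $\Sigma$.
\end{proposition}

\begin{proof}
Let $W$ be one of these spaces and let $2k=\dim W$.

\smallskip\noindent\emph{Step 1: a chain of triangles on $S$.}
We start from $\cI_{P_0}=K_0(P_0,\emptyset)$, with $P_0\subset C_0$ general, and remove the points of $P_0$ one at a time. All triangles are of the form \eqref{EqElementary} with $a=0$ and $j=1$. Suppose we have reached $K_0(P\sqcup\{y\},A)$, with $y\in P_0$.

First we go \emph{up}. Choose a general point $p\in S$ and a general curve $C\in|H|$ through $p$. We get a triangle
$$K_0(P\sqcup\{y\},A)\to K_1(P\sqcup\{y,p\},A)\to G^+\coloneqq\cO_C(H-p).$$
Then we go \emph{down}, in one of two ways.
\begin{enumerate}
\item[(I)] Choose a general curve $C'\in|H|$ through $y$, and use
$$K_0(P\sqcup\{p\},A)\to K_1(P\sqcup\{y,p\},A)\to G^-\coloneqq\cO_{C'}(H-y).$$
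\item[(II)] Let $C'\in|H|$ be the curve through $y$ and $p$, choose a general point $z\in C'$, and use
$$K_0(P,A\sqcup\{z\})\to K_1(P\sqcup\{y,p\},A)\to G^-\coloneqq\cO_{C'}(H+z-y-p).$$
\end{enumerate}
The curves are smooth of genus $2$ and avoid the remaining points. In case (II) we have $p\neq\iota(y)$, so $h^0(\cO_{C'}(y+p))=1$. Proposition~\ref{PropTriangle} therefore applies to all these triangles.

Call such a pair of triangles a \emph{block}. It replaces $y$ by a general point of $S$, namely $p$ in case (I) and $z$ in case (II). To reach $W(0,s)$, we use $n_0-s$ blocks of type (I) and $s$ blocks of type (II). To reach $W(1,0)$, we use $n_0$ blocks of type (I) and then go up once more. In all cases there are exactly $k$ sheaves $G^+$ and $l\coloneqq n_0$ sheaves $G^-$.

\smallskip\noindent\emph{Step 2: deforming the chain.}
Let $\mathcal C$ be the iterated fibre product, over the intermediate objects, of the germ $\mathcal L$ of Lemma~\ref{LemmaFixed} and the germs $\cZ$ of the successive triangles. By Proposition~\ref{PropTriangle}(3), it is smooth over $B$. A triangle leading from an object $E_{\rm in}$ to an object $E_{\rm out}$ increases the dimension by $n(E_{\rm out})-n(E_{\rm in})+2$. So $\mathcal C$ has relative dimension $k+2(k+l)$.

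Recording the last object and the sheaves $G^\pm$ gives a map
$$\mathcal C_b\longrightarrow W\times F^k\times F^l .$$
Since $\mathcal L_b$ is Lagrangian, Proposition~\ref{PropTriangle}(2) gives on $\mathcal C_b$ the identity
\begin{equation}\label{EqChain}
\omega_W=\sum_{i=1}^k\omega_{G_i^+}-\sum_{i=1}^l\omega_{G_i^-}.
\end{equation}

\smallskip\noindent\emph{Step 3: transversality.}
Over $b_0$, each block depends on $5$ parameters, counting $y\in C_0$. The extra step for $W(1,0)$ depends on $3$. The total is $3k+2l$, and the parameters can be recovered from the objects. So they are local coordinates on $\mathcal C_{b_0}$.

At a general chain, the map to the last object is smooth. Its fibre is a product of one threefold for each block, and of one curve for the extra step. On this curve $C$ moves, and hence so does $G^+$.

In a block of type (I), the point $p$ is fixed and the threefold has coordinates $(y,C';C)$. In a block of type (II), the point $z$ is fixed and the coordinates are $(C',p;C)$, with $y\in C'\cap C_0$ locally determined by $C'$. In both cases, $G^-$ depends only on the first two coordinates and determines them locally. When they are fixed, $G^+$ determines the last coordinate $C$, which is its support.

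Thus, at a general chain, the differential of $G^-$ on the threefold has rank $2$, and that of $G^+$ is nonzero on its kernel. Choose a Lagrangian plane in $T_{G^-}M(r)$ transverse to the image of the first differential. Choose a hyperplane in $T_{G^+}M(r)$ transverse to the image of the kernel, and similarly for the extra step. The fibre is then immersed in $M(r)^{k+l}$, transversally to a sum of $k$ hyperplanes and $l$ Lagrangian planes.

These conditions are open on $\mathcal C$. Hence $\mathcal C_b\to W$ is smooth, and its fibres, which have dimension $k+2l$, are immersed in $F^{k+l}$ with the same transversality.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $W^\circ\subset W$ be a dense smooth open subscheme on which $\omega$ is symplectic. Let $Z\subset W^\circ\times F^{k+l}$ be the Zariski closure of the image of $\mathcal C_b$. As $\mathcal C_b$ is open in an algebraic variety, \eqref{EqChain} holds on the smooth locus of $Z$. It therefore holds after pullback to any smooth variety mapping to $Z$.

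For $x$ in a nonempty analytic open subset of $W^\circ$, apply Lemma~\ref{LemmaPositivity} to the Zariski closure of the image of the fibre of $\mathcal C_b$ over $x$. It shows that $Z_x$ meets $D^k\times R^l$. Hence
$$Z\times_{F^{k+l}}\big(\widetilde D^{k}\times R^{l}\big)$$
dominates $W^\circ$. Choose in it an irreducible subvariety $\Gamma$ which is dominant and generically finite over $W^\circ$. On $\Gamma$ the forms $\omega_{G_i^-}$ vanish, since $R$ is Lagrangian. By \eqref{EqUniruled} and \eqref{EqChain}, the form $\omega_W$ is then the pullback of $\sum_{i=1}^k\mathrm{pr}_i^*\sigma_\Sigma$ under $\Gamma\to\Sigma^k$.
\end{proof}

\begin{theorem}\label{ThmSquareTwo}
Let $n\geq3$. Every manifold of K3$^{[n]}$-type with a polarization of square $2$ and divisibility $1$ is surface decomposable.
\end{theorem}

\begin{proof}
Take $d=n-1$. By Theorem~\ref{ThmDeform}(2), the family $\cM(e)$ is the universal deformation of $(S^{[n]},H)$. Its very general fibre is birational to $W(0,0)$, so it is decomposable by Proposition~\ref{PropBase}. The moduli space of polarized manifolds of K3$^{[n]}$-type of square $2$ and divisibility $1$ is irreducible \cite{Apostolov}. We conclude by Lemma~\ref{LemmaSpecialization}, applied to a family over an irreducible base which surjects onto it.
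\end{proof}

\subsection{The other polarizations}

\begin{proposition}\label{PropInduction}
For $1\leq j\leq d+1$, the spaces $J(j)$ and $W(j,0)$ are decomposable.
\end{proposition}

\begin{proof}
We use three kinds of triangles \eqref{EqElementary}, with all points general. In the table, $C$ is a curve of $|jH|$, except in line (b), where it is a curve of $|H|$. Recall that $n_0=d+1$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|ccc|cccc}
 & $E'$ & $E$ & $G$ & $|P|$ & $|A|$ & $|P'|$ & $|A'|$\\ \hline
(a) & $W(0,1)$ & $W(j,0)$ & $J(j)$ & $n_0-1$ & $0$ & $j^2+1$ & $1$\\
(b) & $W(-1,s+2)$ & $W(0,s)$ & $J(1)$ & $n_0-1-s$ & $s$ & $1$ & $2$\\
(c) & $W(-1,j+1)$ & $W(j-1,0)$ & $J(j)$ & $n_0-j$ & $0$ & $j^2-j+1$ & $j+1$
\end{tabular}
\end{center}
Here $0\leq s\leq n_0-1$ and $1\leq j\leq n_0$, so all cardinalities are nonnegative. Each line satisfies \eqref{EqAcute}. By Proposition~\ref{PropTriangle}, it gives a Lagrangian subvariety of the product of the three spaces listed, which dominates each factor. By Lemma~\ref{LemmaTwoOfThree}, if two spaces in a line are decomposable, so is the third.

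Proposition~\ref{PropBase} gives $W(1,0)$ and all $W(0,s)$. Line (a) with $j=1$ then gives $J(1)$. Line (b) gives $W(-1,s')$ for $2\leq s'\leq n_0+1$. Now let $2\leq j\leq n_0$, and assume that $W(j-1,0)$ is decomposable. Line (c) gives $J(j)$, and line (a) gives $W(j,0)$.
\end{proof}

\begin{theorem}\label{ThmAll}
If $j\geq0$ and $n\geq j^2+\max(j,3)$, then every $(X,h)\in\fF_{n,j}$ is surface decomposable.
\end{theorem}

\begin{proof}
The case $j=0$ is Theorem~\ref{ThmSquareTwo}. For $j\geq1$, put $d=n-1-j^2$. The assumption says that $d\geq2$ and $j\leq d+1$. We have $n_j=n$. By Theorem~\ref{ThmDeform}(2) and \eqref{EqPolarization}, the family $\cM(v_j)$ is the universal deformation of $(S^{[n]},h_{n,j})$. Its very general fibre is birational to $W(j,0)$, which is decomposable by Proposition~\ref{PropInduction}. Lemma~\ref{LemmaSpecialization} extends this to all of $\fF_{n,j}$.
\end{proof}

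For $n\geq3$, the inequality holds for all $j<\lfloor\sqrt n\rfloor$. The resulting components are distinct, because the lattice $h_{n,j}^\perp\simeq N^\perp$ has discriminant $4(n-1-j^2)$.

\begin{corollary}\label{CorCover}
Under the same assumption, every $(X,h)\in\fF_{n,j}$ is covered by algebraically coisotropic subvarieties of codimension $k$, for each $1\leq k\leq n$. In particular, O'Grady's conjecture holds for $X$.
\end{corollary}

\begin{proof}
This implication is due to Voisin \cite{VoisinTri}. Take a decomposition \eqref{EqDecomposition}, and let $C_i\subset\Sigma_i$ move in a very ample linear system, for $i\leq k$. The subvarieties
$$\phi\big(\psi^{-1}(C_1\times\dots\times C_k\times\Sigma_{k+1}\times\dots\times\Sigma_n)\big)$$
cover $X$, and the general one has codimension $k$. On its generically finite cover in $\Gamma$, the form $\sigma$ is pulled back from $\Sigma_{k+1}\times\dots\times\Sigma_n$. So it is coisotropic with algebraic characteristic leaves. For $k=n$ it is Lagrangian.
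\end{proof}

\end{document}
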